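\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\bf R}}
\def\N{{\bf N}}
\def\C{{\bf C}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\Op{{\rm Op}}
\def\WF{{\rm WF}}
\def\tr{{\rm tr}\,}
\def\la{\langle}
\def\ra{\rangle}
\def\pf{\noindent{\it Proof.} }
\def\qed{\hfill$\Box$\medskip}
\begin{document}
\title{Real Instantons and Borel Summability of Semiclassical Eigenvalue Expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For analytic potential wells with a unique non-degenerate absolute minimum, in any dimension, the Borel transform of the low-lying semiclassical eigenvalues is shown to be analytic on the positive axis away from the sums of the actions of the real instantons. If there are no real instantons, the eigenvalues are recovered exactly from their perturbation series. In particular the ground state expansion is Borel summable for every convex polynomial well with positive definite quadratic and leading parts.
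\end{abstract}

\section{Introduction and statement of the results}

The study of perturbation theory at large order by Br\'ezin, Le Guillou, Parisi and Zinn-Justin \cite{BLZ,BPZ} led to a rule which is in constant use in physics. The expansion around a unique absolute minimum should be Borel summable unless the imaginary time equations of motion have real solutions of finite action, the real instantons; and the singularities of the Borel transform on the positive axis should lie at the actions of such solutions. A path integral argument in this direction, mainly for one degree of freedom, is given in \cite{SSV}. This paper deals with the rule for the Schr\"odinger operators in $L^2(\R^d)$
\be
H(h)=-h^2\Delta+V(x),\qquad h\to0^+ ,
\ee
under the following standing assumption.
\begin{itemize}
\item[(A1)] $V(0)=0$, $V(x)\ge c|x|^2$ on $\R^d$ with $c>0$, and $V$ extends to a holomorphic function of at most polynomial growth in a strip $|\im x|<\delta_0$.
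\end{itemize}
After a rotation the quadratic part of $V$ is $V_2=\sum\omega_j^2x_j^2$, $\omega_j>0$. The eigenvalues of $H_0=-\Delta+V_2$ are the numbers $\sum(2n_j+1)\omega_j$, $n_j=0,1,\dots$. The closest rigorous results are the following.
\begin{enumerate}
\item If $z_0$ is an eigenvalue of $H_0$ of multiplicity $m$, exactly $m$ eigenvalues $E_j(h)$ of $H(h)$ satisfy $E_j(h)/h\to z_0$. They have Rayleigh-Schr\"odinger expansions to all orders \cite{Si,HS1}. For analytic potentials a suitable truncation is exponentially accurate \cite{To}.
\item If $V-V_2$ is a positive homogeneous polynomial, a power of $h$ becomes a coupling constant by scaling, and Borel summability holds (\cite{GGS}; see \cite{HP} for degenerate levels). Distributional Borel summability \cite{DBS} has been proved for certain unstable homogeneous perturbations \cite{Ca,Ca2}.
\item For $d=1$ and polynomial $V$ the eigenvalues have been studied by the exact WKB method \cite{Vo,DDP}; see \cite{Ne,Ni} for the summability of WKB solutions. This method belongs to the theory of ordinary differential equations.
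\item In any dimension, Harg\'e \cite{Ha} proved the Borel summability of the partition function for a class of small perturbations $V-V_2$. The smallness depends on the time, and he points out that the eigenvalues are not covered.
\end{enumerate}
To our knowledge, the summability of the eigenvalues of a general well in dimension $d\ge2$ has remained open, even for convex polynomials, and so has the role of the real instantons. We answer both questions by developing the idea used by Caliceti \cite{Ca} for the odd anharmonic oscillators, which builds on \cite{VH,Stark}. Near the boundary of a Nevanlinna disk the operator retains only a weak dissipation. Together with a complex distortion adapted to the potential, this is still enough for the stability of the eigenvalues, and stability provides a Borel transform in the sense of distributions.

Write $\rho=(x,\xi)\in\R^{2d}$ and
\[
p=\xi^2-V(x),\qquad w=\xi^2+V(x),\qquad H_p=2\xi\cdot\partial_x+\nabla V\cdot\partial_\xi .
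\]
A {\it trajectory} is an integral curve $\rho(s)$ of $H_p$. A {\it real instanton} is a non-constant trajectory with $\rho(s)\to0$ as $s\to\pm\infty$. It lies in $\{p=0\}$, and its {\it action} is $\int\xi\cdot dx=\int w\,ds$. Let $\Sigma$ be the set of all finite sums of such actions, repetitions being allowed. Fix $z_0$ as in Item 1 and an integer $\ell\ge1$, and set
\be
f(h)=\sum_{j=1}^m\bigl(E_j(h)/h\bigr)^\ell\sim\sum_{n=0}^\infty a_nh^n .
\ee
(Only integer powers occur: see Lemma \ref{gevrey}.) For a simple level, such as the ground state, and $\ell=1$, this is the perturbation series of the eigenvalue. For a multiple level, the functions with $\ell=1,\dots,m$ determine the $E_j(h)$.

\begin{theorem}\label{main}
Assume {\rm (A1)}. There is a distribution $B$ on $\R$, supported in $[0,\infty)$, with the following properties.
\begin{itemize}
\item[(i)] The series $b(t)=\sum a_nt^n/n!$ has positive radius of convergence, and $B=1_{t\ge0}\,b$ near $t=0$.
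\item[(ii)] $B$ is real analytic near every $t_0>0$ which does not belong to $\Sigma$.
\item[(iii)] For all small $h>0$,
\be\label{riesz}
f(h)=\lim_{N\to\infty}\frac1h\int_0^{Nh}\Bigl(1-\frac{t}{Nh}\Bigr)^NB(t)\,dt .
\ee
The integral stands for $N!(Nh)^{-N}$ times the value at $Nh$ of the $(N+1)$-fold primitive of $B$, which is continuous there.
\end{itemize}
\end{theorem}

The kernel in (\ref{riesz}) tends to $e^{-t/h}$. To obtain an absolutely convergent Laplace integral we use dilation analyticity, and a no-return condition which excludes approximate instantons as well as exact ones.
\begin{itemize}
\item[(A2)] For $x\in\R^d$ the function $\theta\mapsto V(e^\theta x)$ extends holomorphically to a fixed disk $|\theta|<\theta_0$, where $|V(e^\theta x)|\le CV(x)$. Moreover $x\cdot\nabla V\ge cV$ for $|x|\ge R_0$.
\item[(NR)] For each neighbourhood $\mathcal U$ of $0$ in $\R^{2d}$ there is another one, $\mathcal U'$, such that every arc of trajectory with both ends in $\mathcal U'$ lies in $\mathcal U$.
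\end{itemize}

\begin{theorem}\label{borel}
Assume {\rm (A1)}.
\begin{itemize}
\item[(i)] If there is no real instanton, then $b$ continues analytically along the whole positive axis, and (\ref{riesz}) holds with $B$ equal to this continuation.
\item[(ii)] If {\rm (A2)} and {\rm (NR)} hold, then there is no real instanton and the series is Borel summable in the ordinary sense: for small $h>0$,
\[
f(h)=\frac1h\int_0^\infty e^{-t/h}b(t)\,dt ,
\]
and the integral converges absolutely.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Under {\rm (A1)} and {\rm (A2)}, ordinary Borel summability holds if $2V+x\cdot\nabla V>0$ for $x\neq0$, in particular if $V$ is convex. It also holds if $d=1$ or if $V$ is radial, whatever the number of critical points of $V$.
\end{corollary}

\begin{remark}{\rm
\begin{enumerate}
\item (A1) and (A2) hold for every polynomial with $V(0)=0$ and $V>0$ elsewhere whose quadratic and leading homogeneous parts are positive definite. They also hold for $V=\omega^2x^2+k(1-e^{-x^2/2})$, $k>-2\omega^2$, the example whose eigenvalues are left untreated in \cite{Ha}.
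\item Theorem \ref{main} requires no hypothesis on the classical flow, on the non-degeneracy of the instantons or on the frequencies. The real instantons are the geodesic loops through $0$ of the metric $V\,dx^2$, so (ii) is an analogue of the Poisson relation for the wave trace \cite{Ch,DG}.
\end{enumerate}}
\end{remark}

The proof has two parts. In Section 2 a stability argument continues $f$ to a logarithmic region of the $1/h$-plane and, under (A2) and (NR), to a Nevanlinna disk. In Section 3 we locate the singularities of $B$ by a complex distortion which acts jointly on $\rho$ and on the Borel variable $t$. It is generated by an escape function, as in the theory of resonances of \cite{HS2}. The function we need exists as soon as $t_0\notin\Sigma$.

\section{Analytic continuation of the eigenvalues to a Nevanlinna disk}

For $\re\lambda>0$ let
\[
A(\lambda)=-\lambda^{-1}\Delta+\lambda V
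\]
be defined by its sectorial form on $\mathcal Q=\{u\in H^1:V^{1/2}u\in L^2\}$. This is a holomorphic family of type B with compact resolvents, and $A(1/h)=H(h)/h$. Let $\Gamma$ be a circle centred at $z_0$ with no other eigenvalue of $H_0$ on it or inside it. Set
\[
\Omega_K=\{\lambda\in\C:\re\lambda\ge K\log(2+|\im\lambda|)\}.
\]
This section is devoted to the following stability result.

\begin{theorem}\label{stab}
For $K$ large and $\lambda\in\Omega_K$, $A(\lambda)$ has no eigenvalue on $\Gamma$, and the corresponding Riesz projection $\Pi(\lambda)$ has rank $m$. Thus
\[
F(\lambda)=\lambda^{-1}\tr\bigl(A(\lambda)^\ell\,\Pi(\lambda)\bigr)
\]
is holomorphic and $O(|\lambda|^{-1})$ in $\Omega_K$, and $F(1/h)=hf(h)$. Under {\rm (A2)} and {\rm (NR)} the same holds in a half-plane $\re\lambda\ge K$, i.e. in a Nevanlinna disk of the $h$-plane.
\end{theorem}

We denote by $\Op$ the Weyl quantization with an auxiliary parameter $\hbar>0$, and by $S(1)$ the symbols which are bounded with all their derivatives. We use the standard semiclassical calculus \cite{DS,Zw}. Inner products are linear in the first variable. Fix a smooth non-increasing function $\chi_0$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and $r_0>0$ such that
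\be\label{virial}
H_p(x\cdot\xi)=2\xi^2+x\cdot\nabla V\ge w\qquad\hbox{for }|\rho|\le2r_0 .
\ee
In the first lemma we allow an additional position variable $\sigma\in\R$, for use in Section 3.

\begin{lemma}\label{gard}
Let $q=\alpha(\sigma)\xi^2+\beta(\sigma)W(x)+r\ge0$, where $\alpha,\beta,r\in S(1)$, $\alpha,\beta\ge c>0$, and $W$ is $V$ or $|x|^2$. Then $\Op(q)\ge-C\hbar$.
\end{lemma}
\pf Take $\psi(s)\le s$ smooth, non-decreasing, equal to $s$ for $s\le c^{-1}\sup|r|$ and constant for large $s$. The symbol $\alpha\psi(\xi^2)+\beta\psi(W)+r$ is non-negative and in $S(1)$, so the sharp G\aa rding inequality applies to it. The rest of $q$ is a non-negative function of $(\xi,\sigma)$ plus a non-negative function of $(x,\sigma)$. Both have non-negative quantizations. \qed

In the next four lemmas we consider a sequence of solutions of
\[
A(\lambda)u=zu,\qquad \|u\|=1,\qquad \im\lambda\le0,\qquad a\equiv\re\lambda\to\infty ,
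\]
along which $z$ converges. The index is omitted, and constants do not depend on it. We put $\hbar=1/|\lambda|$ and assume one of two conditions:
\begin{itemize}
\item[(I)] $a/\log|\lambda|\to\infty$;
\item[(II)] $a=O(\log|\lambda|)$, and (A2), (NR) hold.
\end{itemize}
With $\nu=\hbar|\im\lambda|$ we have
\be\label{split}
A(\lambda)=a\,\Op(w)+\frac{i\nu}{\hbar}\,\Op(p),
\ee
and $\nu\to1$ in case (II). We aim to show that $\lim z$ is an eigenvalue of $H_0$.

\begin{lemma}\label{agmon}
We have $a\|xu\|^2\le C$. In case (I), $u$ and all its derivatives are $O(\hbar^\infty)$ on compact subsets of $\R^d\setminus\{0\}$.
\end{lemma}
\pf By (\ref{split}), $a\la\Op(w)u,u\ra=\re z$, which gives the first assertion. Let $\psi=\delta\min(|x|^2,1)$, with $\delta$ so small that $4|\nabla\psi|^2\le V$, and let $v=e^{a\psi}u$. Pairing the equation with $e^{2a\psi}u$ and using $a\hbar\le1$, we obtain
\begin{align*}
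\re z\,\|v\|^2&\ge a\bigl(\hbar^2\|\nabla v\|^2-2\hbar\|\nabla v\|\,\|v\nabla\psi\|-\|v\nabla\psi\|^2+\|V^{1/2}v\|^2\bigr)\\
&\ge\tfrac a2\|V^{1/2}v\|^2 .
\end{align*}
So half of the mass of $v$ lies in a ball $|x|^2\le C/a$, on which $e^{a\psi}$ is bounded. Hence $\|v\|\le C$. Interior elliptic estimates lose only powers of $|\lambda|$, and the second assertion follows. \qed

In case (II) the dissipation is too weak to give such a decay, and we study the semiclassical wave front set $\WF(u)$ instead. Recall that $\rho\notin\WF(u)$ means $\|\Op(\zeta)u\|=O(\hbar^\infty)$ for some $\zeta\in C_0^\infty$ with $\zeta(\rho)\ne0$.

\begin{lemma}\label{incoming}
In case (II), $\WF(u)\subset Z\equiv\{p=0,\ x\cdot\xi\ge-C_0\}$ for some $C_0$.
\end{lemma}
\pf By (\ref{split}), $\hbar(A-z)$ is elliptic where $p\neq0$. Let $D=\Op(x\cdot\xi)$. Conjugation by the dilation $e^{i\theta D/\hbar}$ turns $A(\lambda)$ into $A_\theta=-\lambda^{-1}e^{-2\theta}\Delta+\lambda V(e^\theta x)$. By (A2), $V(e^{is}x)=V+is\,x\cdot\nabla V+O(s^2V)$. Hence, for a small fixed $s_0>0$,
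\[
\re\la\hbar A_{is}v,v\ra\ge c\,(a\hbar+s)\la\Op(w)v,v\ra-C\|v\|^2,\qquad 0\le s\le s_0 .
\]
For each $\lambda$, $A_\theta$ is therefore a holomorphic family of type B with compact resolvents near the segment $[0,is_0]$. By dilation analyticity and O'Connor's lemma (\cite{RS}, XIII.10--11), $v=e^{-s_0D/\hbar}u$ exists and $A_{is_0}v=zv$. The last inequality gives $\la\Op(w)v,v\ra\le C\|v\|^2$. Since $V\ge c|x|^2$, it follows that $|\la Dv,v\ra|\le C_1\|v\|^2$. By Jensen's inequality,
\[
1=\|e^{s_0D/\hbar}v\|^2\ge e^{-2s_0C_1/\hbar}\|v\|^2 .
\]
Thus the spectral component of $u$ in $\{D\le-C_1-1\}$ has norm at most $e^{-s_0/\hbar}$. For $\psi\in C_0^\infty(\R)$, $\psi(D)$ is microlocally a pseudodifferential operator with principal symbol $\psi(x\cdot\xi)$. So we can take $C_0=C_1+1$. \qed

\begin{lemma}\label{outgoing}
In case (II) there is $r_1>0$ such that $x\cdot\xi>0$ at all points of $\WF(u)$ with $0<|x|<r_1$.
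\end{lemma}
\pf For $r>0$ let $\mathcal K_r$ be the closure of the union of the forward trajectories starting in $\{|\rho|\le r\}$. We first prove that $\WF(u)\subset\mathcal K_r$.

Since $\mathcal K_r$ is forward invariant, the distance $d_r$ to it satisfies $H_pd_r\le Cd_r$ almost everywhere on each compact set. Let $\Lambda$ be the mollification of $1+\hbar^{-1/4}d_r$ at scale $\hbar^{1/4}$. Then $\Lambda=1$ for $|\rho|\le r/2$, and on compact sets
\[
1\le\Lambda\le C\hbar^{-1/4},\qquad H_p\Lambda\le C\Lambda,\qquad|\partial^\gamma\Lambda|\le C_\gamma\hbar^{-|\gamma|/4}\quad(\gamma\neq0).
\]
Let $S^M$ be the class of symbols supported in a fixed compact set whose derivatives of order $k$ are $O(\hbar^{-k/4}\Lambda^M)$. In these classes each step of the calculus gains $\hbar^{1/2}$, and so does the sharp G\aa rding inequality. We claim that $\|\Op(c)u\|=O(1)$ for all $c\in S^M$ and all $M\in\N$. This is clear for $M=0$. Assume it for $M-1$; then $\la\Op(c)u,u\ra=O(1)$ for $c\in S^{2M-2}$.

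The function $Y=|x|^2+x\cdot\xi$ is proper on $Z$. On $Z$ we also have $H_pY=2V+x\cdot\nabla V+4x\cdot\xi$, which is positive when $Y$ is large. For $R$ large let $\zeta=\chi_0(Y/R)\zeta_1$, where $0\le\zeta_1\in C_0^\infty$ equals $1$ near $Z\cap\{Y\le2R\}$. Then $H_p\zeta\le0$ near $Z$. Put $\beta=\zeta\Lambda^M$ and $v=\Op(\beta)u$. The symbols $\beta^2$, $\beta H_p\beta$ and $\beta\{w,\beta\}$ belong to $\hbar^{-1/2}S^{2M-2}$, and $\beta H_p\beta\le C\beta^2$ near $Z$. Using (\ref{split}), $a\hbar^{1/2}\to0$, Lemma \ref{incoming} and the sharp G\aa rding inequality, we get
\begin{align*}
a\la\Op(w)v,v\ra-\re z\,\|v\|^2&=\re\la[A,\Op(\beta)]u,v\ra\\
&=\nu\la\Op(\beta H_p\beta)u,u\ra+O(1)\le C\|v\|^2+C .
\end{align*}
On the other hand, let $\theta=\chi_0(8|\rho|/r)$. Then $\|\Op(\theta)v\|=O(1)$, because $\Lambda=1$ near the support of $\theta$. Lemma \ref{gard} applied to $Cw+\theta-1\ge0$ gives $\|v\|^2\le C\la\Op(w)v,v\ra+C$. Since $a\to\infty$, the two inequalities imply $\|v\|=O(1)$. As $R$ is arbitrary and $\WF(u)\subset Z$, the claim for $M$ follows by ellipticity. Near a point outside $\mathcal K_r$ we have $\Lambda\ge c\hbar^{-1/4}$, so such a point is not in $\WF(u)$.

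Now take $\mathcal U=\{|\rho|<r_0\}$ and an open $\mathcal U'$ as in (NR). Let $0\ne\rho_*\in\WF(u)\cap\mathcal U'$. Since $\rho_*\in\mathcal K_r$ for all $r$, there are arcs of trajectories whose initial points tend to $0$ and whose final points tend to $\rho_*$. They eventually lie in $\mathcal U$, and the integrals of $w$ along them are bounded below by a positive constant. By (\ref{virial}), $x\cdot\xi>0$ at $\rho_*$. It remains to note that $\{p=0,\ |x|<r_1\}\subset\mathcal U'$ for small $r_1$. \qed

The next proof is a form of the iterated regularity argument at a radial point of \cite{HMV}.

\begin{lemma}\label{limit}
In both cases (I) and (II), $\lim z$ is an eigenvalue of $H_0$.
\end{lemma}
\pf Near $0$ the equation $|\nabla\phi|^2=V$ has a smooth solution $\phi=\frac12\sum\omega_jx_j^2+O(|x|^3)$ (\cite{DS}, Ch.~3). Take $r_1$ so small that $\phi''\ge\omega_*>0$ for $|x|<r_1$ and, in case (II), that Lemma \ref{outgoing} holds. On this ball
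\be\label{conj}
e^{\lambda\phi}A\,e^{-\lambda\phi}=-\lambda^{-1}\Delta+2\nabla\phi\cdot\nabla+\Delta\phi .
\ee
Define the tensors $u_k=e^{-\lambda\phi}\nabla^k(e^{\lambda\phi}u)$. Differentiating the equation $k$ times, we find
\be\label{uk}
(A-z)u_k+2\phi''_{(k)}u_k=\sum_{j<k}c_{kj}(x)u_j .
\ee
Here $\phi''_{(k)}\ge k\omega_*$ is the sum of the actions of $\phi''$ on the $k$ indices, and the $c_{kj}$ are smooth and independent of $\lambda$. Fix $k\ge1$ with $2k\omega_*-\re z\ge1$.

Call a cut-off $0\le\chi\in C_0^\infty(|x|<r_1)$ admissible if it is a non-increasing function of $|x|$ equal to $1$ near $0$, and set $n_j(\chi)=a^{-j/2}\|\chi u_j\|$. Pair (\ref{uk}) with $\chi^2u_k$ and use $\re\lambda^{\pm1}>0$. This gives
\be\label{basic}
\|\chi u_k\|^2\le C\sum_{j<k}\|\chi u_j\|^2-2\mathcal F,\qquad\mathcal F=\re\bigl(\lambda^{-1}\la\nabla\chi^2\cdot\nabla u_k,u_k\ra\bigr).
\ee
In case (I), $\mathcal F=O(\hbar^\infty)$ by Lemma \ref{agmon}. In case (II) we write
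\[
\mathcal F=\nu\la\Op(-\xi\cdot\nabla\chi^2)u_k,u_k\ra-\tfrac12a\hbar^2\la(\Delta\chi^2)u_k,u_k\ra .
\]
The symbol $-\xi\cdot\nabla\chi^2$ is non-negative where $x\cdot\xi\ge0$, and $u$ is negligible for large $|\xi|$ by ellipticity. By Lemma \ref{outgoing} and the sharp G\aa rding inequality,
\be\label{flux}
\mathcal F\ge-C\hbar\|\tilde\chi u_k\|^2-O(\hbar^\infty)
\ee
for any admissible $\tilde\chi$ equal to $1$ near the support of $\chi$. Thus (\ref{flux}) holds in both cases.

Now put $y=\sqrt a\,x$, $\phi_a(y)=a\phi(x)$, $W(y)=a^{-d/4}e^{\lambda\phi(x)}u(x)$ and $d\pi=\chi(x)^2e^{-2\phi_a}dy$. Then $n_j(\chi)$ is the norm of $\nabla_y^jW$ in $L^2(d\pi)$. For a smooth tensor $Y$, integrate the divergence of $y\,|Y|^2\chi^2e^{-2\phi_a}$. Since $y\cdot\nabla\chi^2\le0$ and $y\cdot\nabla\phi_a\ge\omega_*|y|^2$,
\[
\int(2\omega_*|y|^2-d)\,|Y|^2d\pi\le2\int|y|\,|Y|\,|\nabla Y|\,d\pi .
\]
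Hence $n_j\le Cn_{j+1}+C\|\nabla^jW\|_{L^2(|y|\le R)}$ for a fixed $R$. By the usual interpolation inequality on this fixed ball, $n_j\le C(n_k+1)$ for $j<k$. Then (\ref{basic}) and (\ref{flux}) yield
\[
n_k(\chi)^2\le C/a+C\hbar\,n_k(\tilde\chi)^2 .
\]
Elliptic estimates give $n_k=O(\hbar^{-k})$ for every admissible cut-off. Applying the last inequality to $2k+1$ nested cut-offs, we conclude that $n_k(\chi)\to0$.

A subsequence of $W$ therefore converges in $L^2_{\rm loc}$ to a polynomial $W_\infty$, which is not zero because $a\|xu\|^2\le C$. We may assume that $a/\lambda$ has a limit $\gamma$. By (\ref{conj}),
\[
-\gamma\Delta W_\infty+\sum_j\omega_j(2y_j\partial_j+1)W_\infty=(\lim z)\,W_\infty .
\]
The coefficient of a monomial of highest degree shows that $\lim z=\sum(2n_j+1)\omega_j$ for some integers $n_j\ge0$. \qed

\noindent{\it Proof of Theorem \ref{stab}.} Suppose that for every $K$ some $A(\lambda)$, with $\lambda$ in the region concerned, has an eigenvalue on $\Gamma$. By complex conjugation we may assume $\im\lambda\le0$. Letting $K\to\infty$ and passing to a subsequence, we obtain a sequence of type (I) or (II) with $\lim z\in\Gamma$. This contradicts Lemma \ref{limit}. So $\Pi(\lambda)$ is holomorphic for some $K$. Its rank is constant, and equals $m$ for large real $\lambda$ by \cite{Si}. \qed

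\section{Singularities of the Borel transform and Borel summability}

Fix $t_0>0$, $t_0\notin\Sigma$. The analyticity of $B$ at $t_0$ will follow from an estimate of the high derivatives of $F$ along a complex ray, in the spirit of the Post-Widder inversion formula.

\begin{theorem}\label{deriv}
There are $\kappa,\epsilon,C>0$ such that, with $\mu_c=\kappa+\epsilon-i$ and for all large $n$,
\be\label{pw}
|F^{(n)}(\tau\mu_c)|\le C\,n\,t_0^n\,e^{-n(1+2\epsilon/\kappa)}\qquad\hbox{whenever }\ n\le\kappa t_0\tau\le n+1 .
\ee
\end{theorem}

We first construct an escape function for the vector field
\[
X=H_p+w\,\partial_t\qquad\hbox{on }\R^{2d}_\rho\times\R_t .
\]
The use of a cost function as a Lyapunov function is borrowed from the theory of chain recurrence (see \cite{Pa}).

\begin{lemma}\label{escape}
There is a real function $G(\rho,t)$, with Fourier transform in $C_0^\infty(\R^{2d+1})$, such that, setting $g(t)=G(0,t)$:
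\[
{\rm (a)}\ \ \partial_\rho G(0,t)=0;\qquad{\rm (b)}\ \ XG\ge-w/2;\qquad{\rm (c)}\ \ g(0)-g(t_0)>4t_0 .
\]
\end{lemma}
\pf Call $\int|\dot\gamma-X(\gamma)|\,ds$ the cost of a piecewise $C^1$ curve $\gamma$. Let $L(\rho,t)$ be the infimum of the costs of the curves from $(0,0)$ to $(\rho,t)$. The function $L$ is $1$-Lipschitz and non-increasing along $X$, and $L(0,0)=0$. We claim that $L_0\equiv L(0,t_0)>0$.

On a curve starting at $(0,0)$ use the parameter $d\tau=(w+|\dot\gamma-X|+\eta)\,ds$, with $\eta>0$ as small as we wish, and put $\alpha=w\,ds/d\tau\in[0,1]$. Then $\int(1-\alpha)\,d\tau$ is arbitrarily close to the cost, and
\be\label{control}
\Bigl|\frac{d\rho}{d\tau}-\alpha\frac{H_p}{w}\Bigr|\le1-\alpha,\qquad\Bigl|\frac{dt}{d\tau}-\alpha\Bigr|\le1-\alpha ,
\ee
where $\alpha H_p/w$ is read as $0$ at $\rho=0$. So upper bounds on the cost and on the final value of $t$ bound the $\tau$-length. They also bound the curve. Indeed $w\ge c|\rho|^2$ gives $|d|x|^2/d\tau|\le C+2|x|$, and $d\xi/d\tau$ is bounded when $x$ is bounded and $|\xi|\ge1$.

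Suppose $L_0=0$, and take curves ending at $(0,t_0)$ whose cost tends to $0$. Their $\tau$-lengths tend to $t_0$, and by (\ref{control}) the functions $|\rho|^2\rho$ are uniformly Lipschitz in $\tau$. So a subsequence converges uniformly to a continuous curve $\rho(\tau)$, $0\le\tau\le t_0$, which vanishes at both ends and solves $d\rho/d\tau=H_p/w$ where $\rho\ne0$. By (\ref{virial}) and (\ref{control}), $x\cdot\xi$ increases at rate at least $1$ on every interval where $|\rho(\tau)|<r_0$. Hence $\rho(\tau)$ has finitely many zeros. The arc between two consecutive zeros is a real instanton, whose action is the length of the interval. This gives $t_0\in\Sigma$, a contradiction, and the claim is proved.

By the bounds above, the Lipschitz function
\[
G_1=6t_0\,(1-L/L_0)_+\,\chi_0(t/T)
\]
has compact support. For $T$ large, $XG_1\ge-w/8$ almost everywhere, $G_1(0,0)=6t_0$ and $G_1(0,t_0)=0$. For small $r>0$ let $G_2$ be the mollification of $G_1$ at scale $r^3$, so that $XG_2\ge-w/8-Cr^3$. Put
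\[
G_3=G_2+\chi_0(|\rho|/r)\bigl(G_2(0,t)-G_2(\rho,t)\bigr).
\]
This function is Lipschitz uniformly in $r$, and independent of $\rho$ for $|\rho|\le r$. Therefore $XG_3\ge-Cw/r$ for $|\rho|\le2r$, while $XG_3\ge-(1/8+Cr)w$ elsewhere. Take $0\le\chi_1\in C_0^\infty(\R)$ equal to $1$ on the $t$-support of $G_3$ for all small $r$, and set
\[
G_4=G_3+Mr\arctan(x\cdot\xi/r^2)\,\chi_0(|\rho|/r_0)\,\chi_1(t).
\]
By (\ref{virial}), $X$ applied to the new term is at least $-CMrw$ everywhere, and at least $Mw/(5r)-CMrw$ for $|\rho|\le2r$. Choosing first $M$ large and then $r$ small, we obtain $G_4\in C_0^\infty$ which satisfies (a), (c) and $XG_4\ge-w/4$.

Finally take a real function $\theta(\rho)$ with $\hat\theta\in C_0^\infty$, $\theta(0)=1$, $\nabla\theta(0)=0$. By (a) we can write $G_4=g_4(t)\theta(\rho)+\sum\rho_j\rho_kG_{jk}(\rho,t)$ with Schwartz functions $g_4,G_{jk}$. Approximate these in the Schwartz topology by real functions with Fourier transforms in $C_0^\infty$. This preserves (a) and (c), and changes $XG_4$ by at most an arbitrarily small multiple of $|\rho|^2\le Cw$. \qed

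Next we choose $\kappa$. Let $\varphi_1,\dots,\varphi_m$ be a real orthonormal basis of $\ker(H_0-z_0)$. For $\re\mu>0$ the operator $A_0(\mu)=-\mu^{-1}\Delta_y+\mu V_2(y)$ has the same spectrum as $H_0$. Its Riesz projection $\Pi_0(\mu)$ at $z_0$ has kernel $\mu^{d/2}\sum_j\varphi_j(\mu^{1/2}y)\varphi_j(\mu^{1/2}y')$. At $\mu=-i$ the functions $\varphi_j(\mu^{1/2}y)$ are linearly independent tempered distributions. So there are Hermite functions $e_1,\dots,e_m$ (eigenfunctions of $-\Delta+|y|^2$) for which the matrix $\int\varphi_j(\mu^{1/2}y)e_k(y)\,dy$ is invertible at $\mu=-i$. We fix $0<\kappa\le1/8$ so that
\[
N^0(\mu)=\bigl(\la\Pi_0(\mu)e_k,e_j\ra\bigr)_{j,k}
\]
extends to a holomorphic invertible matrix on $|\mu+i|\le4\kappa$.

\begin{definition}{\rm
For $0<\epsilon\le\kappa$ and $\sigma\in\R$ set
\[
\mu(\sigma)=\mu_c-\kappa e^{i\sigma/\kappa},\qquad P=\mu(\sigma)^{-1}\xi^2+\mu(\sigma)V(x).
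\]
We work in $L^2(\R^d_x\times\R_\sigma)$, and $t$ is the momentum conjugate to $\sigma$. Thus $\mathcal A=\hbar^{-1}\Op(P)$ acts, for each $\sigma$, as $A(\mu(\sigma)/\hbar)$. The distortions are the bounded invertible operators
\[
U_s=e^{-s\Op(G)/\hbar}\ \hbox{ on }L^2(\R^{d+1}),\qquad T_s=e^{-s\Op(g)/\hbar}\ \hbox{ on }L^2(\R).
\]
We identify functions of $x$ with functions of $y=x/\sqrt\hbar$ by the unitary scaling.}
\end{definition}

The number $\epsilon$ will be fixed and small, and $\hbar\to0$. Since $\re\mu\ge\epsilon$, the disk bounded by $\mu(\sigma)/\hbar$ lies in $\Omega_K$ for small $\hbar$. So $(\mathcal A-z)^{-1}$ exists for $z\in\Gamma$. The operator $\Op(G)$ maps $L^2$ to functions which are Schwartz in $x$, hence $U_s$ preserves $L^2(\R;\mathcal Q)$.

\begin{lemma}\label{egorov}
Let $\beta$ be one of the symbols $P$, $|\rho|^2$, $G-g$. For small real $s$,
\[
U_s\Op(\beta)U_s^{-1}=\Op(\beta_s)+O_{L^2\to L^2}(\hbar^2),\qquad
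\beta_s=\sum_{n\ge0}\frac{(is)^n}{n!}H_G^n\beta=\beta+isH_G\beta+s^2r_s ,
\]
where $H_G=\{G,\cdot\}$. The symbols $H_G\beta$ and $r_s$ are bounded in $S(1)$ and are $O(|\rho|^2)$, uniformly in $s$ and $\epsilon$.
\end{lemma}
\pf As in \cite{BGP}, we use the norms $\|c\|_\delta=\int e^{\delta|\zeta|}\,d|\hat c|(\zeta)$ on symbols whose Fourier transform is a measure. They dominate the norm of $\Op(c)$ and, for $\delta>0$, all the $S(1)$ seminorms. Let $H_G^\hbar c$ be the symbol of $\frac i\hbar[\Op(G),\Op(c)]$. On the Fourier side $H_G^\hbar$ is a convolution with $\hat G$, weighted by $\frac2\hbar\sin(\frac\hbar2\,\zeta\wedge\zeta')$, where $\wedge$ is the symplectic product. For $H_G$ the weight is $\zeta\wedge\zeta'$. Hence, for $0<\delta'<\delta\le1$,
\[
\|H^\hbar_Gc\|_{\delta'}+\|H_Gc\|_{\delta'}\le\frac{C\|c\|_\delta}{\delta-\delta'},\qquad
\|(H^\hbar_G-H_G)c\|_{\delta'}\le\frac{C\hbar^2\|c\|_\delta}{(\delta-\delta')^3}.
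\]

We claim that, for some $\delta>0$, $\|H_G\beta\|_\delta\le C$ and $\|(H_G^\hbar-H_G)\beta\|_\delta\le C\hbar^2$. For $G-g$ this follows from the above. The other two symbols are sums of a function of $(x,\sigma)$ and a function of $(\xi,\sigma)$. Write $G=\int\tilde G(x,k)e^{ik\cdot(\xi,t)}dk$, with $k$ in a compact set. For $c=c(x,\sigma)$,
\[
H_G^\hbar c=\frac i\hbar\int\tilde G(x,k)\,e^{ik\cdot(\xi,t)}\Bigl[c\bigl((x,\sigma)+\tfrac\hbar2k\bigr)-c\bigl((x,\sigma)-\tfrac\hbar2k\bigr)\Bigr]dk ,
\]
and there is a similar formula for $c(\xi,\sigma)$. By (A1) and Taylor's formula, $H_Gc$ and $\hbar^{-2}(H_G^\hbar-H_G)c$ are holomorphic in a fixed strip, periodic in $\sigma$, and uniformly rapidly decreasing in $(\rho,t)$. This proves the claim.

Dividing $[\delta/2,\delta]$ into $n$ equal steps, we now get
\[
\|H_G^n\beta\|_{\delta/2}\le(Cn)^n,\qquad\|(H_G^\hbar)^n\beta-H_G^n\beta\|_{\delta/2}\le\hbar^2(Cn)^n .
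\]
Summing the commutator series for $U_s\Op(\beta)U_s^{-1}$, in which all terms after the first are bounded operators, we obtain the formula. Finally, by Lemma \ref{escape}(a), $H_G$ preserves the functions which vanish to second order on $\{\rho=0\}$. \qed

\begin{lemma}\label{resolv}
For $\epsilon$ small there is $C$ such that, for all $z\in\Gamma$ and all small $\hbar$,
\[
\|U_\epsilon(\mathcal A-z)^{-1}U_\epsilon^{-1}\|\le C,\qquad\|(\mathcal A-z)^{-1}\|\le C .
\]
\end{lemma}
\pf We use only properties (a) and (b) of $G$, so the second bound is the case $G=0$ of the first. Let $q=P_\epsilon$ be given by Lemma \ref{egorov}, and $Q=U_\epsilon\mathcal AU_\epsilon^{-1}=\hbar^{-1}\Op(q)+O(\hbar)$.

Write $\mu=-i+\epsilon+\delta$ with $\delta=\kappa(1-e^{i\sigma/\kappa})$. Then $\re\delta=|\delta|^2/2\kappa$ and $\mu'=-i+O(|\delta|)$. Hence
\begin{align*}
\re P&=\re\mu\,\bigl(|\mu|^{-2}\xi^2+V\bigr)\ge\Bigl(\epsilon+\frac{|\delta|^2}{4\kappa}-C\epsilon(\epsilon+|\delta|)\Bigr)w,\\
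iH_GP&=-iH_PG=XG+O\bigl((\epsilon+|\delta|)|\rho|^2\bigr).
\end{align*}
By (b) we obtain $\re q\ge(\epsilon/2-C\epsilon^2)w\ge\epsilon w/4$ for small $\epsilon$, which we now fix. Lemma \ref{gard} gives, for $u\in L^2(\R;\mathcal Q)$,
\be\label{coerc}
\|\nabla_yu\|^2+\|yu\|^2\le C\bigl(\|(Q-z)u\|^2+\|u\|^2\bigr).
\ee

Let $q_2(\rho;\sigma,t)$ be the quadratic part of $q$ at $\rho=0$. Its real part is uniformly positive definite. Near $\rho=0$ we have $q=P\circ\Phi$, where $\Phi=\exp(i\epsilon H_G)$ is a complex canonical transformation preserving $\{\rho=0\}$. The linearization of the Hamilton field of $q$ at a point of $\{\rho=0\}$ is therefore similar to that of $P$ at the image point. The non-zero eigenvalues of the latter are $\pm2i\omega_j$, whatever the value of $\mu$. We now use a theorem of Sj\"ostrand \cite{Sj}: if a quadratic form has positive definite real part, and its Hamilton field has the eigenvalues $\pm2i\nu_j$ with $\re\nu_j>0$, then its Weyl quantization with $\hbar=1$ has the discrete spectrum $\{\sum(2n_j+1)\nu_j\}$. Thus the operator $Q_2(\sigma,t)$ on $L^2(\R^d_y)$ with symbol $q_2$ has the same spectrum as $H_0$, for all $(\sigma,t)$.

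The forms $q_2$ range in a compact set of forms with these properties. So, for a Hermite function $e$, global ellipticity shows that $\psi(\sigma,t)=(Q_2(\sigma,t)^*-\bar z)^{-1}e$ is bounded in $\mathcal S(\R^d)$ with all its derivatives in $(\sigma,t)$, uniformly in $z\in\Gamma$. By Taylor's formula
\[
\hbar^{-1}q(\sqrt\hbar\,Y;\sigma,t)=q_2(Y;\sigma,t)+O\bigl(\sqrt\hbar\,(1+|Y|)^M\bigr)
\]
for some $M$, with all derivatives. Quantize the vector-valued symbol $\psi$ in $(\sigma,t)$. The calculus with operator-valued symbols gives
\[
(Q-z)^*\Op(\psi)v=e\otimes v+O(\sqrt\hbar)\|v\|,\qquad v\in L^2(\R).
\]
Hence the component of $u$ along $e$ has norm at most $C_e\bigl(\|(Q-z)u\|+\sqrt\hbar\|u\|\bigr)$. Use this for the finitely many Hermite functions of energy at most $N$, and (\ref{coerc}) for the rest:
\[
\|u\|\le C_N\bigl(\|(Q-z)u\|+\sqrt\hbar\|u\|\bigr)+CN^{-1/2}\|u\| .
\]
Taking first $N$ large and then $\hbar$ small, we get $\|u\|\le C\|(Q-z)u\|$. It suffices to apply this to $u=U_\epsilon(\mathcal A-z)^{-1}U_\epsilon^{-1}u'$, $u'\in L^2$. \qed

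\begin{lemma}\label{test}
Let $e$ be a Hermite function and $Jv=e\otimes v$. Then $\|U_sJT_s^{-1}\|\le C$ for small real $s$, uniformly in $\hbar$.
\end{lemma}
\pf Put $v_s=U_sJT_s^{-1}v$. Since $\Op(|\rho|^2)J=\hbar c_eJ$ for a constant $c_e$, we have $U_s\Op(|\rho|^2)U_s^{-1}v_s=\hbar c_ev_s$. By Lemma \ref{egorov}, the symbol of this operator has real part at least $|\rho|^2/2$. Lemma \ref{gard} then gives $\la\Op(|\rho|^2)v_s,v_s\ra\le C\hbar\|v_s\|^2$. Next,
\[
\hbar\,\partial_sv_s=-U_s\Op(G-g)U_s^{-1}v_s ,
\]
and $(G-g)_s=O(|\rho|^2)$. By Lemmas \ref{egorov} and \ref{gard} again,
\[
\hbar\bigl|\partial_s\|v_s\|^2\bigr|\le C\la\Op(|\rho|^2)v_s,v_s\ra+C\hbar\|v_s\|^2\le C\hbar\|v_s\|^2 .
\]
Gronwall's inequality concludes the proof. \qed

\noindent{\it Proof of Theorem \ref{deriv}.} For a bounded matrix function $M(\sigma)$, acting by multiplication, let $|M|_\theta=\|T_{\theta\epsilon}MT_{\theta\epsilon}^{-1}\|$, $0\le\theta\le1$. These norms are submultiplicative, and $|M|_0$ is the supremum norm. By the three lines theorem,
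\be\label{three}
|M|_{1/2}^2\le|M|_0\,|M|_1 .
\ee
Multiplication by $e^{in\sigma/\kappa}$ translates the momentum $t$ by $n\hbar/\kappa$. So $|e^{in\sigma/\kappa}|_\theta\le(3/2)^n$ for $n\ge0$, if $\epsilon\sup|g'|\le\kappa\log(3/2)$. A function holomorphic on $|\mu+i|\le4\kappa$, evaluated at $\mu(\sigma)$, is a power series in $e^{i\sigma/\kappa}$ with coefficients $O(2^{-n})$. Hence $N^0$, $(N^0)^{-1}$ and $\mu^{-1}$ have norms $|\cdot|_\theta$ bounded uniformly in $\hbar$.

For $l=0$ and $l=\ell$, and with $\lambda=\mu(\sigma)/\hbar$, consider the $m\times m$ matrices
\[
N_l(\sigma)=\bigl(\la A(\lambda)^l\Pi(\lambda)e_k,e_j\ra\bigr)_{j,k}=\frac1{2\pi i}\oint_\Gamma z^l\bigl(\la(z-A(\lambda))^{-1}e_k,e_j\ra\bigr)_{j,k}\,dz .
\]
If $J_k$ corresponds to $e_k$, then
\[
T_\epsilon J_j^*(z-\mathcal A)^{-1}J_kT_\epsilon^{-1}=\bigl(U_{-\epsilon}J_jT_{-\epsilon}^{-1}\bigr)^*\;U_\epsilon(z-\mathcal A)^{-1}U_\epsilon^{-1}\;\bigl(U_\epsilon J_kT_\epsilon^{-1}\bigr).
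\]
By Lemmas \ref{resolv} and \ref{test}, $|N_l|_0+|N_l|_1\le C$. Moreover $(z-A_0(\mu))^{-1}e_k$ is bounded in $\mathcal S$, so the resolvent identity and Lemma \ref{resolv} give $|N_0-N^0|_0=O(\sqrt\hbar)$. By (\ref{three}), $|N_\ell|_{1/2}\le C$ and $|N_0-N^0|_{1/2}\to0$. A Neumann series shows that $N_0$ is invertible, with $|N_0^{-1}|_{1/2}\le C$. Since $\Pi$ has rank $m$, the matrix $N_\ell N_0^{-1}$ is similar to the restriction of $A^\ell$ to the range of $\Pi$. Taking the trace, we obtain
\be\label{mult}
|F(\mu(\cdot)/\hbar)|_{1/2}\le C .
\ee

With $\tau=1/\hbar$, Taylor's formula reads
\[
F(\tau\mu(\sigma))=\sum_{n\ge0}c_ne^{in\sigma/\kappa},\qquad c_n=\frac{(-\kappa\tau)^n}{n!}F^{(n)}(\tau\mu_c).
\]
Apply (\ref{mult}) to functions whose momentum is supported in an arbitrarily short interval around $0$. The terms of the series then give orthogonal contributions, so that
\[
|c_n|\le C\exp\Bigl(\frac{\epsilon\tau}2\bigl[g(n/\kappa\tau)-g(0)\bigr]\Bigr).
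\]
If $n\le\kappa t_0\tau\le n+1$, then $n/\kappa\tau\to t_0$, and Lemma \ref{escape}(c) gives $|c_n|\le Ce^{-2n\epsilon/\kappa}$ for large $n$. Since $n!\,(\kappa\tau)^{-n}\le Cn\,t_0^ne^{-n}$, (\ref{pw}) follows. \qed

We also need remainder estimates on the real axis. They are close to the results of \cite{To}, and we give a short proof under our assumptions.

\begin{lemma}\label{gevrey}
There are numbers $a_n$ with $|a_n|\le C^{n+1}n!$ such that, for all $N\ge1$ and all small $h>0$,
\[
\Bigl|f(h)-\sum_{n<N}a_nh^n\Bigr|\le C^{N+1}N!\,h^N .
\]
\end{lemma}
\pf For $L=1,2,\dots$ and complex $\gamma$ with $|\gamma|\le\eta/L$, let
\[
H_L(\gamma)=H_0+1_{|y|\le L}\bigl(\gamma^{-2}V(\gamma y)-V_2(y)\bigr).
\]
The perturbation is at most $C\eta|y|^2$ in modulus. Fix $\eta$ small. For any operator $H$ which differs from $H_0$ by a potential with this bound, the resolvent on $\Gamma$ is uniformly bounded and the Riesz projection $\Pi_H$ has rank $m$. Since the real part of the potential of $H$ is at least $c|y|^2$, the Agmon inequality
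\[
\|e^{\delta|y|^2}u\|\le C\|u\|+C\|e^{\delta|y|^2}(H-z)u\|
\]
holds for bounded $z$ and a small $\delta>0$. Applied successively to an orthonormal basis of the range of $\Pi_H$ in which $H$ is triangular, it gives $\|e^{\delta|y|^2}\Pi_H\|\le C$.

The function $f_L=\tr(H_L^\ell\,\Pi_{H_L})$ is holomorphic in $\gamma$, and even, as the reflection $y\to-y$ shows. So it is holomorphic in $h=\gamma^2$. Put $d_0=f_1$ and $d_L=f_{L+1}-f_L$. Along the segment from $H_L$ to $H_{L+1}$, the derivative of $\tr(H^\ell\Pi_H)$ is $\ell\,\tr\bigl((H_{L+1}-H_L)H^{\ell-1}\Pi_H\bigr)$, and $H_{L+1}-H_L$ is supported in $|y|\ge L$. Hence
\[
|d_L(h)|\le Ce^{-cL^2}\qquad\hbox{for }|h|\le\eta^2/(L+1)^2 .
\]
For $h>0$ let $L(h)$ be the integer part of $\eta/(2\sqrt h)$. In the variable $y=x/\sqrt h$, the self-adjoint operators $H(h)/h$ and $H_{L(h)}(\sqrt h)$ coincide on $|y|\le L(h)$, and both satisfy the Agmon inequality. Cutting off the eigenfunctions and using the min-max principle, we get
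\[
f(h)=\sum_{L<L(h)}d_L(h)+O(e^{-c/h}).
\]
Let $a_n$ be the sum over all $L$ of the $n$-th Taylor coefficients of the $d_L$. By Cauchy's estimates, the Taylor remainder of order $N$ of $d_L$ for $L<L(h)$, and its Taylor polynomial of degree $N-1$ for $L\ge L(h)$, are both bounded by $C^{N+1}(L+1)^{2N}e^{-cL^2}h^N$. The lemma follows from $\sum_L(L+1)^{2N}e^{-cL^2}\le C^{N+1}N!$ and $e^{-c/h}\le N!\,(h/c)^N$. \qed

\noindent{\it Proof of Theorem \ref{main}.} Orient $\partial\Omega_K$ upwards, and define
\be\label{defB}
B(\psi)=\frac1{2\pi i}\int_{\partial\Omega_K}F(\lambda)\Bigl(\int e^{\lambda t}\psi(t)\,dt\Bigr)d\lambda,\qquad\psi\in C_0^\infty(\R).
\ee
On $\partial\Omega_K$ we have $|e^{\lambda t}|=(2+|\im\lambda|)^{Kt}$. So the inner integral decreases rapidly, and $B$ is a distribution.

(i) By Lemma \ref{gevrey}, $b$ has positive radius of convergence. For small $t_1>0$ the function $F_1(\lambda)=\int_0^{t_1}e^{-\lambda t}b(t)\,dt$ has, on the real axis, the same expansion as $F$ with the same type of remainder estimates. Optimizing in $N$ we get $F-F_1=O(e^{-c\lambda})$ there, for some $0<c<t_1$. The function $e^{c\lambda}\lambda^{-cK}(F-F_1)$ is of exponential type in $\Omega_K$, and bounded on $\partial\Omega_K$ and on the real half-line. By the Phragm\'en-Lindel\"of principle in each half of $\Omega_K$, it is bounded. If $\psi$ is supported in $t<c$, we can therefore close the contour to the right, and $F-F_1$ contributes nothing to (\ref{defB}). For $F_1$ the contour can be moved to a vertical line, and its contribution is $\int_0^{t_1}b\psi\,dt$. Thus $B=1_{t\ge0}\,b$ on $(-\infty,c)$.

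(ii) Let $B_-(t)$ be the integral of $(2\pi i)^{-1}e^{\lambda t}F(\lambda)$ over the lower half of $\partial\Omega_K$. It is holomorphic for $\im t<0$. Since $F(\bar\lambda)=\overline{F(\lambda)}$,
\[
B=B_-(t-i0)+\overline{B_-(t-i0)} .
\]
So it is enough to continue $B_-$ holomorphically to a neighbourhood of $t_0$. Put $\lambda_n=n\mu_c/(\kappa t_0)$ and fix $n_0$ large. For $t=t_0-is$ with $s$ large the contour can be moved to the ray $\R_+\mu_c$. Up to an entire function and a constant factor, $B_-(t)$ is then the integral of $e^{\lambda t}F(\lambda)$ along this ray from $\lambda_{n_0}$ to infinity. Integrate by parts $n_0$ times, and then once more beyond each of the points $\lambda_{n+1}$, $n\ge n_0$. Apart from finitely many boundary terms at $\lambda_{n_0}$, which are holomorphic for $t\ne0$, the result is
\[
\sum_{n\ge n_0}(-t)^{-n}\Bigl[\int_{\lambda_n}^{\lambda_{n+1}}e^{\lambda t}F^{(n)}(\lambda)\,d\lambda-\frac1t\,e^{\lambda_{n+1}t}F^{(n)}(\lambda_{n+1})\Bigr].
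\]
The remainders tend to $0$ for large $s$, because $|F^{(n)}|\le Ct_0^n$ beyond $\lambda_n$ by Cauchy's estimate. Now let $t=t_0-is$ with any $s\ge0$. Then $|t|\ge t_0$, and $|e^{\lambda t}|\le Ce^{n(1+\epsilon/\kappa)}$ on $[\lambda_n,\lambda_{n+1}]$. By Theorem \ref{deriv} the $n$-th term is $O(ne^{-n\epsilon/\kappa})$. Moving $t$ by at most a small $\delta$ multiplies this bound by at most $e^{C\delta n}$. So the series converges uniformly on a neighbourhood of the half-line $\{t_0-is:s\ge0\}$, and it provides the continuation.

(iii) The $(N+1)$-fold primitive of $B$ which vanishes for $t<0$ is given by the integral of $(2\pi i)^{-1}e^{\lambda t}\lambda^{-N-1}F(\lambda)$ over $\partial\Omega_K$. This converges absolutely, and is continuous, for $Kt<N$. Let $\mathcal C$ be the curve $\zeta=1+\frac14\log(1+s^2)+is$, $s\in\R$. For $h$ small we have $Kh<1/2$ and $h^{-1}\mathcal C\subset\Omega_K$. After a shift of contour, the integral in (\ref{riesz}) becomes
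\[
\frac{N!}{N^N}\,\frac1{2\pi i}\int_{\mathcal C}e^{N\zeta}\zeta^{-N-1}F(\zeta/h)\,d\zeta .
\]
The kernel has integral $1$ by the residue theorem, and its modulus is at most $C\sqrt N(1+s^2)^{-N/4}$. So it is an approximate identity at $\zeta=1$, and the limit is $F(1/h)=hf(h)$. \qed

\noindent{\it Proof of Theorem \ref{borel}.} If there is no real instanton, $\Sigma$ contains no positive number, and (i) follows from Theorem \ref{main}. Long arcs of an instanton would violate (NR), so (i) applies under the assumptions of (ii). By Theorem \ref{stab}, $F$ then belongs to the Hardy space $H^2$ of a half-plane $\re\lambda>K'$, and the contour in (\ref{defB}) can be moved to a vertical line. By the Paley-Wiener theorem, $e^{-K't}B\in L^2(0,\infty)$ and $F(\lambda)=\int_0^\infty e^{-\lambda t}B(t)\,dt$ for $\re\lambda>K'$. The integral converges absolutely by the Schwarz inequality. \qed

\noindent{\it Proof of Corollary \ref{cor}.} We verify (NR). By (A2) the open set $\mathcal O=\{|x|>R_0,\ x\cdot\xi>0\}$ is forward invariant. Every non-constant trajectory which tends to $0$ as $s\to-\infty$ enters $\mathcal O$. Indeed it lies in $\{p=0\}$. In the first case $x\cdot\xi=\frac14\,d|x|^2/ds$ is positive and increasing along it, its derivative being $2V+x\cdot\nabla V$. In the other two cases $x$ moves along a ray with speed $2\sqrt V>0$.

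Suppose that (NR) fails for a ball $\mathcal U$, which we may take of radius less than $r_0$. Then there are arcs which leave $\mathcal U$ and whose two ends tend to $0$. Along a subsequence, their first points $\rho_n$ on $\partial\mathcal U$ converge to some $\rho_*$. The backward trajectory of $\rho_*$ stays in $\overline{\mathcal U}$, so it tends to $0$ by (\ref{virial}). Hence the forward trajectory of $\rho_*$ enters $\mathcal O$. By continuous dependence, the forward trajectories of the $\rho_n$ stay at a fixed positive distance from $0$ for large $n$, which is a contradiction. \qed

\begin{remark}{\rm
\begin{enumerate}
\item If real instantons exist, the infimum $S_0$ of their actions is positive, since by (\ref{virial}) each of them leaves the ball $|\rho|\le2r_0$. Theorem \ref{main} shows that $b$ continues analytically along $[0,S_0)$. In particular, complex classical solutions produce no singularity on this segment, even when their action is real.
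\item Like the classical Poisson relation, Theorem \ref{main}(ii) is an inclusion. We do not prove that the points of $\Sigma$ are actually singular, nor that $B$ is an analytic continuation of $b$ beyond $S_0$.
\item If there is no real instanton but (NR) or (A2) fails, we recover the eigenvalues through the means (\ref{riesz}), and we do not know whether the Laplace integral converges. No lower bound is claimed for the width of the complex neighbourhood of $\R_+$ to which $b$ extends.
\end{enumerate}}
\end{remark}

\end{document}
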